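\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[compact]{titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Ramsey Problems and Shadows:\\ Hedgehogs and the Multicolor Erd\H{o}s--Hajnal Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\em hedgehog} $K_t^+$ is the triple system obtained from the complete graph $K_t$ by adding a different new vertex to each edge. Let $R(K_t^+;k)$ be its $k$-color Ramsey number. Conlon, Fox and R\"odl showed that this is polynomial in $t$ for $k=2$ and at least exponential for $k=4$, and left open whether it is polynomial for $k=3$. We prove that
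\[ R(K_t^+;2)=\Theta(t^2) \qquad\mbox{and}\qquad R(K_t^+;3)\geq t^{\Omega(\log t/\log\log t)}. \]
The first result removes the logarithm from a bound of Fox and Li. The second is within a factor $\log\log t$ in the exponent of the known upper bound.

The second result comes from a $4$-coloring of the edges of $K_N$ in which no triangle has the first three colors, and every set of $\exp(9\sqrt{\log N\log\log N})$ vertices spans all four. The same construction disproves the multicolor Erd\H{o}s--Hajnal conjecture for every number of colors greater than two. The two-color result is obtained by working in the shadow of a triple system and sampling its vertices at random.
\end{abstract}

\section{Introduction}

A {\em $3$-graph} is a family of triples from a finite set. For a $3$-graph $F$, the {\em Ramsey number} $R(F;k)$ is the least $n$ such that every $k$-coloring of the triples of an $n$-set contains a monochromatic copy of $F$. In their work on Tur\'an numbers of paths and cycles, Kostochka, Mubayi and Verstra\"ete~\cite{KMV} attach to each pair in the shadow of a $3$-graph the list of vertices that complete it to an edge. They then use a random sample of the vertices to reach a part of the shadow where the lists are under control. In this paper we apply that idea to a two-color Ramsey problem, where a random sample contains a clique whose lists have distinct representatives. With three colors, we build a coloring in which every large set of vertices contains, for each color, a pair with an empty list.

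\subsection{Definitions of hedgehogs and patterns.}
The {\em expansion} $G^+$ of a graph $G$ is the $3$-graph obtained by adding to each edge of $G$ a new vertex, with different edges receiving different vertices (see the survey~\cite{MV}). The expansion $K_t^+$ is called the {\em hedgehog}. It has $t+\binom t2$ vertices, and the $t$ vertices of $K_t$ form its {\em body}.

A {\em pattern} is a complete graph with colored edges, and a {\em subpattern} is its restriction to a set of vertices. A coloring of the edges of $K_N$ is {\em $P$-free} if it contains no copy of the pattern $P$ with the same colors. In a coloring with a given set of $k$ colors, a set of vertices is {\em homogeneous} if its edges miss at least one of the $k$ colors.

A {\em module} of a pattern is a set $M$ of vertices such that each vertex outside $M$ is joined to all of $M$ in a single color. A pattern is {\em prime} if it has at least three vertices and its only module with more than one vertex is the whole vertex set. A prime pattern is never monochromatic. Two examples are the {\em rainbow triangle}, whose edges have colors $1$, $2$ and $3$, and the $2$-coloring of $K_4$ in which each color forms a path with three edges.

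\subsection{The multicolor Erd\H{o}s--Hajnal conjecture.}
Erd\H{o}s and Hajnal~\cite{EH} proved that for every $k\geq 2$ and every pattern $P$ with colors from a given set of $k$ colors, each $P$-free $k$-coloring of $K_N$ has a homogeneous set of size $\exp(\Omega(\sqrt{\log N}))$. They conjectured that there is always one of size $N^{\varepsilon}$, where $\varepsilon=\varepsilon(P,k)>0$. The case $k=2$ is their well-known conjecture on induced subgraphs, for which Buci\'c, Nguyen, Scott and Seymour~\cite{BNSS} obtained the bound $\exp(\Omega(\sqrt{\log N\log\log N}))$.

For $k=3$, Fox, Grinshpun and Pach~\cite{FGP} proved the conjecture for the rainbow triangle, and Axenovich, Snyder and Weber~\cite{ASW} studied other families of triangles. Axenovich, Riasanovsky and Weber~\cite{ARW} reduced the general conjecture to patterns that use either all the colors or all but one. Conlon, Fox and R\"odl~\cite{CFR} singled out the open case of the rainbow triangle with $k=4$. Our main result shows that the conjecture is false in this case, and false for every $k\geq 3$.

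\begin{theorem}\label{main}
Let $s\geq 2$ and let $P$ be a prime pattern with colors from $\{1,\dots,s\}$. For sufficiently large $N$, there is a $P$-free coloring of $K_N$ with colors $0,1,\dots,s$ in which every set of at least
\[ \exp\bigl(9\sqrt{\log N\log\log N}\bigr) \]
vertices spans all $s+1$ colors.
\end{theorem}

This decides the conjecture for every pattern that leaves a color unused.

\begin{corollary}\label{char}
Let $P$ be a pattern that uses at most $k-1$ of the $k$ colors. The $k$-color Erd\H{o}s--Hajnal conjecture holds for $P$ if and only if $P$ has no prime subpattern.
\end{corollary}

{\bf Remarks.}

(1) Theorem~\ref{main} shows that for $k\geq 3$ the bound of Erd\H{o}s and Hajnal is best possible up to a factor $O(\sqrt{\log\log N})$ in the exponent.

(2) The conjecture is not saved by requiring $P$ to use all $k$ colors, since a $P$-free coloring also avoids every pattern containing $P$.

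(3) The spare color $0$ is essential to the construction, and we make no claim about $k=2$.

\subsection{The Ramsey number of hedgehogs.}
Conlon, Fox and R\"odl~\cite{CFR} introduced hedgehogs to show that the growth of hypergraph Ramsey numbers can depend strongly on the number of colors. They proved $R(K_t^+;2)=O(t^3)$ and $R(K_t^+;4)\geq 2^{\Omega(t)}$. For three colors they obtained
\[ t^{3-o(1)}\leq R(K_t^+;3)\leq t^{O(\log t)}, \]
and they showed that a polynomial upper bound is equivalent to the case of the Erd\H{o}s--Hajnal conjecture mentioned above. To our knowledge no superpolynomial lower bound was known. It turns out that their upper bound is close to the truth.

\begin{theorem}\label{three}
For sufficiently large $t$,
\[ R(K_t^+;3)\geq t^{\log t/(130\log\log t)}. \]
\end{theorem}

For two colors, it was asked in~\cite{CFR} whether $R(K_t^+;2)=t^{2+o(1)}$. Fox and Li~\cite{FL} confirmed this by proving $R(K_t^+;2)=O(t^2\log t)$, which left open whether the Ramsey number is linear in the number of vertices. Our last theorem shows that it is.

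\begin{theorem}\label{two}
For all $t\geq 2$,
\[ t+\binom t2\leq R(K_t^+;2)\leq 256\,t^2. \]
\end{theorem}

\subsection{Related methods.}
Besides the use of lists and sampling for two colors, as in~\cite{KMV}, we borrow several ideas. The passage from colorings of pairs to colorings of triples (Lemma~\ref{empty}) is from~\cite{CFR}. The double counting in Lemma~\ref{local} goes back to~\cite{CFR,FL}. Fox and Li also peel off body vertices along with vertices reserved for their pairs, and use random sampling and Hall's condition. What saves the logarithm here is that each sampled vertex gets its own codegree threshold.

The vertices in Theorem~\ref{main} are sets, and the color of a pair depends on a residue of the size of its intersection, as in the Ramsey graphs of Frankl and Wilson~\cite{FW}. A random subset of a product was used as a vertex set by Hefty, Horn, King and Pfender~\cite{HHKP}. Applying Janson's inequality to spread families is due to Rossman~\cite{R} (see also~\cite{ALWZ}), and splitting a family into spread pieces is the method of Kupavskii and Zakharov~\cite{KZ}. The new points are the coloring rule in Section~\ref{rule}, and the fact that every large part of a random family has spread pieces with cores of both parities.

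\subsection{Organization.}
Sections~\ref{spread}--\ref{random} contain the lemmas, on spread families, on passing from the shadow to a hedgehog, and on random sampling. Theorem~\ref{main}, Theorem~\ref{three} and Corollary~\ref{char} are proved in Section~\ref{proofmain}. Theorem~\ref{two} is proved in Section~\ref{prooftwo}, using only the lemmas of Section~\ref{shadows}.

\section{Notation and terminology}

\subsection{Shadows and lists.}
We write $[n]=\{1,\dots,n\}$, and $uv$ and $uvw$ for pairs and triples. Logarithms are natural. For a $3$-graph $H$, the {\em list} of a pair $uv$ is
\[ L_H(uv)=\{w: uvw\in H\}, \]
and the {\em shadow} $\partial H$ is the graph of pairs with non-empty lists. A $t$-set $B$ is the body of a hedgehog in $H$ exactly when the sets $L_H(uv)-B$, for pairs $uv\subset B$, have a system of distinct representatives. When triples are colored, $L_c(uv)$ is the list of $uv$ in the $3$-graph of color $c$.

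\subsection{Words.}\label{words}
Fix $s\geq 2$, and let $d$ be an integer that is sufficiently large in terms of $s$. Put
\[ \kappa=d^4,\qquad \ell=d^d,\qquad q=d^{10d},\qquad \lambda=q^{3/4},\qquad Q=2dq\kappa^d,\qquad \tau=Q\ell. \]
Since $\lambda=d^{15d/2}$ and $Q=2d^{14d+1}$, we have
\begin{equation}\label{param}
2^d\kappa^{d+1}\leq \lambda/2,\qquad Q\leq \lambda^2/2,\qquad \tau\leq d^{16d}.
\end{equation}
Let $\Omega$ be the union of disjoint {\em blocks} $\Omega_1,\dots,\Omega_d$, each of size $q$. A {\em partial word} is a subset of $\Omega$ with at most one element in each block, and a {\em word} has exactly one element in each block. So there are $q^d$ words and $(q+1)^d$ partial words. For a family $Y$ of words and $U\subset\Omega$, let $Y(U)=\{y\in Y: U\subset y\}$.

\section{Spread families and tables}\label{spread}

\subsection{Spread families.}
The following families play the role of large sunflowers, but are much cheaper to find.

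\begin{definition}
A family $Y$ of words is {\em spread with core $S$} if $|Y|\geq\ell$, every word of $Y$ contains $S$, and
\[ |Y(U)|\leq \kappa^{-|U|}|Y| \quad\mbox{for all } U\subset\Omega-S. \]
\end{definition}

The core is determined by $Y$, as it is the intersection of all the words in $Y$. In particular $|S|<d$.

\begin{lemma}\label{extract}
Let $Z$ be a family of $\kappa^d\ell$ words, all containing an element $a$. Then $Z$ has a spread subfamily whose core contains $a$.
\end{lemma}

\begin{proof}
Let $S$ be a maximal set such that $a\in S$ and $|Z(S)|\geq\kappa^{-|S|}|Z|$. It exists, since $\{a\}$ has both properties. Let $Y=Z(S)$. As $Y$ is non-empty, $|S|\leq d$, and so $|Y|\geq\ell$. For non-empty $U\subset\Omega-S$, maximality gives
\[ |Y(U)|=|Z(S\cup U)|<\kappa^{-|S|-|U|}|Z|\leq\kappa^{-|U|}|Y|. \qedhere\]
\end{proof}

The next lemma removes exactly one element from a core.

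\begin{lemma}\label{merge}
Let $T\subset\Omega-\Omega_i$, and let $A\subset\Omega_i$ with $|A|\geq\kappa^{d+1}$. Suppose that for each $a\in A$, the family $Y_a$ is spread with core $T\cup\{a\}$ and $|Y_a|\leq\kappa^d\ell$. Then $Y=\bigcup_{a\in A}Y_a$ is spread with core $T$.
\end{lemma}

\begin{proof}
The families $Y_a$ are disjoint, so $|Y|\geq\kappa^{d+1}\ell\geq\kappa|Y_a|$ for all $a\in A$. Let $U\subset\Omega-T$. If $U\cap\Omega_i=\emptyset$, then $|Y_a(U)|\leq\kappa^{-|U|}|Y_a|$ for every $a$, and we sum over $a$. If $U\cap\Omega_i=\{a\}$ with $a\in A$, then
\[ |Y(U)|=|Y_a(U-\{a\})|\leq\kappa^{1-|U|}|Y_a|\leq\kappa^{-|U|}|Y|. \]
In all other cases $Y(U)=\emptyset$.
\end{proof}

\subsection{Tables.}
Call a family of words {\em mixed} if it has a spread subfamily with a core of even size and a spread subfamily with a core of odd size. We show that half of any large family that is not mixed lies in a small set with a short description.

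\begin{definition}
A {\em table} is a sequence $(\mathcal T_1,\dots,\mathcal T_d)$ such that for each $i\in[d]$,

\quad $(a)$ $\mathcal T_i$ is a set of at most $Q$ partial words, each of which meets $\Omega_i$, and

\quad $(b)$ for each $T\subset\Omega-\Omega_i$, fewer than $\kappa^{d+1}$ elements $a\in\Omega_i$ satisfy $T\cup\{a\}\in\mathcal T_i$.

\noindent A word {\em fits} the table if it contains a member of $\mathcal T_i$ for every $i\in[d]$.
\end{definition}

\begin{lemma}\label{table}
If a family $X$ of $\tau$ words is not mixed, then at least $\tau/2$ of its words fit a single table.
\end{lemma}

\begin{proof}
Fix $i\in[d]$ and start with the whole of $X$. As long as some $a\in\Omega_i$ lies in at least $\kappa^d\ell$ remaining words, apply Lemma~\ref{extract} to exactly $\kappa^d\ell$ of them, and remove the resulting spread family. Let $\mathcal T_i$ be the set of cores of the removed families. These families are disjoint and have at least $\ell$ words each, so $|\mathcal T_i|\leq\tau/\ell=Q$ and (a) holds. If (b) failed for some $T$, then by Lemma~\ref{merge} both $T$ and some $T\cup\{a\}$ would be cores of spread subfamilies of $X$, and $X$ would be mixed.

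When the process stops, fewer than $q\kappa^d\ell=\tau/(2d)$ words remain, and every other word of $X$ contains a member of $\mathcal T_i$. Doing this separately for each $i$ gives a table that is fitted by all but at most $\tau/2$ words of $X$.
\end{proof}

\begin{lemma}\label{count}
At most $\lambda^d$ words fit any given table.
\end{lemma}

\begin{proof}
We prove by induction on $m$ that a partial word $W$ missing exactly $m$ blocks is contained in at most $\lambda^m$ words that fit the table. The lemma is the case $W=\emptyset$, and the case $m=0$ is trivial.

Let $m\geq 1$ and let $\Omega_i$ be a block missed by $W$. A fitting word that contains $W$ also contains some $S=T\cup\{a\}\in\mathcal T_i$, where $a\in\Omega_i$ and $T\cap\Omega_i=\emptyset$. In particular $W\cup S$ is a partial word. By (b), at most $2^d\kappa^{d+1}$ choices of $S$ have $T\subset W$, and for these $W\cup S$ misses $m-1$ blocks. By (a) there are at most $Q$ other choices, and for these $W\cup S$ misses at most $m-2$ blocks. By induction and~\eqref{param}, the number of fitting words that contain $W$ is at most
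\[ 2^d\kappa^{d+1}\lambda^{m-1}+Q\lambda^{m-2}\leq\lambda^m. \qedhere\]
\end{proof}

\section{Hedgehogs from shadows}\label{shadows}

\subsection{Three colors.}
To exclude a hedgehog it is enough to keep $K_t$ out of the shadow.

\begin{lemma}[Conlon, Fox and R\"odl~\cite{CFR}]\label{empty}
Suppose the edges of $K_N$ are colored with $0,1,2,3$ so that no triangle has the colors $1,2,3$ and every $t$ vertices span all four colors. Then $R(K_t^+;3)>N$.
\end{lemma}

\begin{proof}
Give each triple a color from $\{1,2,3\}$ that appears on none of its three pairs. Then $L_c(uv)=\emptyset$ whenever the pair $uv$ has color $c$. Every $t$-set contains such a pair for each $c$, so it is not the body of a monochromatic hedgehog.
\end{proof}

\subsection{Two colors.}
With two colors, every vertex has a color in which its lists are well behaved. Apart from a few pairs, either a list has many elements in one small set, or it is long compared with the number of pairs for which this fails.

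\begin{lemma}\label{local}
Let the triples of a finite set be $2$-colored, let $v$ be a vertex, and let $U$ be a set of at least $6t$ other vertices. Then there are a color $c$, an integer $m\geq 0$ and sets $A,E,F\subset U$ with $|A|=6t$, $|E|\leq 2m$ and $|F|<6t$, such that every $u\in U-(A\cup F)$ satisfies

\quad $(a)$ $|L_c(vu)|\geq m$, and

\quad $(b)$ $|L_c(vu)\cap A|\geq 3t$ or $u\in E$.
\end{lemma}

\begin{proof}
Let $m$ be the least integer such that, for some color $c'$, at least $6t$ vertices $w\in U$ have $|L_{c'}(vw)|\leq m$. Let $A$ consist of $6t$ such vertices, and let $c$ be the other color. Let $F$ be the set of $u\in U$ with $|L_c(vu)|<m$. Then (a) holds, and $|F|<6t$ by the minimality of $m$.

Let $E$ be the set of $u\in U-A$ with $|L_c(vu)\cap A|<3t$, so that (b) holds. Each $u\in E$ lies in $L_{c'}(vw)$ for more than $3t$ vertices $w\in A$. Hence $3t|E|\leq m|A|$, which gives $|E|\leq 2m$.
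\end{proof}

\begin{lemma}\label{expand}
Let $H$ be a $3$-graph and let $B=\{v_1,\dots,v_{2t}\}$ be a set of $2t$ vertices. Let $A_1,\dots,A_{2t}$ be pairwise disjoint subsets of $V(H)-B$, and let $m_1,\dots,m_{2t}\geq 0$. For $i<j$, call $v_iv_j$ {\em poor} if $|L_H(v_iv_j)\cap A_i|<3t$. Suppose that for each $i$,

\quad $(a)$ $|L_H(v_iv_j)|\geq m_i$ for all $j>i$, and

\quad $(b)$ at most $m_i/(4t)$ of the pairs $v_iv_j$ with $j>i$ are poor.

\noindent Then $H$ contains $K_t^+$.
\end{lemma}

\begin{proof}
First we choose distinct representatives outside $B$ for the lists of the poor pairs $v_iv_j$, $i<j$, in non-decreasing order of $m_i$. Suppose the current pair has $m_i=m$. By (b) we have $m\geq 4t$, so $|B|\leq m/2$. Also by (b), the number of pairs treated so far, including the current one, is at most $2t\cdot m/(4t)=m/2$. So fewer than $m$ vertices are unavailable, and by (a) there is a representative.

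This uses fewer than $2t^2$ vertices. The sets $A_i$ are disjoint, so there is a set $I$ of $t$ indices $i$ for which $A_i$ contains at most $2t$ used vertices. Now for each pair $v_iv_j$ that is not poor, with $i<j$ in $I$, choose a representative in $L_H(v_iv_j)\cap A_i$. There are at least $3t$ candidates. At most $2t$ of them represent poor pairs and fewer than $t$ represent other pairs, so the choice is possible. Thus $\{v_i:i\in I\}$ is the body of a hedgehog.
\end{proof}

\section{Random sampling}\label{random}

\subsection{Sampling the words.}
There are so few tables that a random family of words has small intersection with the fitting words of each of them.

\begin{lemma}\label{sample}
There is a family $V$ of $d^{2d^2}$ words in which every subfamily of size $\tau$ is mixed.
\end{lemma}

\begin{proof}
Put each word in $V'$ independently with probability $\lambda^{-d}$. Then $|V'|$ is binomial with mean $q^{d/4}=d^{5d^2/2}$, so by Chebyshev's inequality $|V'|\geq d^{2d^2}$ with probability more than $1/2$.

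By Lemma~\ref{count}, the probability that at least $\tau/2$ words of $V'$ fit a given table is at most
\[ \frac{(\lambda^d)^{\tau/2}}{(\tau/2)!}\,(\lambda^{-d})^{\tau/2}=\frac1{(\tau/2)!}\leq 2^{-\tau/2}. \]
A table is described by a sequence of $dQ$ partial words, using the empty one as padding. Since $d^2\log(q+1)=O(d^3\log d)$ and $\ell=d^d$, the number of tables is at most
\[ (q+1)^{d^2Q}\leq 2^{Q\ell/4}=2^{\tau/4}. \]
So with probability more than $1/2$, no table is fitted by $\tau/2$ words of $V'$. Fix $V'$ with both properties, and let $V$ consist of $d^{2d^2}$ of its words. Lemma~\ref{table} completes the proof.
\end{proof}

\subsection{Sampling the labels.}
We use Janson's inequality in the following form (see~\cite[Theorem 2.14]{JLR}).

\begin{proposition}[Janson]\label{janson}
Consider a finite set of independent $0$--$1$ random variables and a finite family $(I_e)$ of non-empty subsets of it. Let $\mathcal A_e$ be the event that all variables in $I_e$ equal $1$. Let $\mu=\sum_e\mathbb P(\mathcal A_e)$, and let $\Delta$ be the sum of $\mathbb P(\mathcal A_e\cap\mathcal A_{e'})$ over ordered pairs $e\neq e'$ with $I_e\cap I_{e'}\neq\emptyset$. Then
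\[ \mathbb P(\mbox{no $\mathcal A_e$ occurs})\leq\exp\Bigl(-\frac{\mu^2}{2(\mu+\Delta)}\Bigr). \]
\end{proposition}

Each word now receives its own labeling of the ground set.

\begin{lemma}\label{labels}
There are maps $f_x:\Omega\to\{0,1,\dots,s\}$, one for each word $x$, with the following property. For every spread family $Y$ with core $S$ and every $c\in\{0,1,\dots,s\}$, there are distinct $x,y\in Y$ such that $x\cap y=S$, $f_x=c$ on $y-x$, and $f_y=c$ on $x-y$.
\end{lemma}

\begin{proof}
Choose all values $f_x(a)$ independently and uniformly, and let $p=1/(s+1)$. Fix $Y$ and $c$, and put $M=|Y|$ and $r=d-|S|\geq 1$. Call $y-S$ the {\em petal} of $y\in Y$.

As $Y$ is spread, the petal of a given word meets the petals of at most $dM/\kappa\leq M/2$ words of $Y$, itself included. So at least $M^2/4$ pairs $e=\{x,y\}\subset Y$ have disjoint petals, that is, $x\cap y=S$. For each such pair, let $\mathcal A_e$ be the event that $f_x=c$ on $y-S$ and $f_y=c$ on $x-S$. We apply Proposition~\ref{janson} to the indicator variables of the events $f_x(a)=c$. Each $\mathcal A_e$ involves $2r$ of them, so
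\[ \mu\geq M^2p^{2r}/4. \]

Let $e=\{x,y\}$. If $e'\neq e$ shares a variable with $e$, then $e'$ contains $x$ or $y$. If $e'=\{x,z\}$, then the number of shared variables is $j=|(y\cap z)-S|$, and $\mathbb P(\mathcal A_{e'}\mid\mathcal A_e)=p^{2r-j}$. Since $Y$ is spread, at most $d^j\kappa^{-j}M$ words $z$ give a particular value of $j$. The same holds with $x$ and $y$ exchanged. Therefore
\[ \frac{\Delta}{\mu}\leq 2Mp^{2r}\sum_{j\geq 1}\Bigl(\frac{d}{p\kappa}\Bigr)^j\leq\frac{4dMp^{2r-1}}{\kappa}. \]
Using $M\geq d^d$, $\kappa=d^4$ and the fact that $d$ is large, we get
\[ \frac{\mu^2}{2(\mu+\Delta)}\geq\min\Bigl\{\frac{M^2p^{2d}}{16},\ \frac{Mp\kappa}{64d}\Bigr\}=\frac{pd^3M}{64}. \]
There are at most $q^{dM}=\exp(10Md^2\log d)$ families of $M$ words. Hence the probability that the conclusion fails for some $Y$ and $c$ is at most
\[ (s+1)\sum_{M\geq\ell}\exp\Bigl(M\Bigl(10d^2\log d-\frac{pd^3}{64}\Bigr)\Bigr)<1. \qedhere\]
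\end{proof}

\section{Proof of Theorem~\ref{main} and its consequences}\label{proofmain}

\subsection{Part I : The coloring.}\label{rule}
By renaming colors we may assume that $P$ uses color $1$. Being prime, it also uses one of the colors $2,\dots,s$. Let $V$ be given by Lemma~\ref{sample} and the maps $f_x$ by Lemma~\ref{labels}. For distinct $x,y\in V$ and $c\in[s]$, give the pair $xy$ color $c$ if

\begin{center}
\begin{tabular}{cl}
(i) & $f_x=c$ on $y-x$ and $f_y=c$ on $x-y$, and\\
(ii) & $|x\cap y|$ is even if $c=1$, and odd if $c\geq 2$.
\end{tabular}
\end{center}

\noindent Since $y-x\neq\emptyset$, at most one $c$ satisfies (i). All remaining pairs get color $0$.

\medskip

{\bf Claim 1.} {\it The coloring is $P$-free.}

\begin{proof}
Suppose $C\subset V$ spans a copy of $P$, so that no pair in $C$ has color $0$. For $a\in\Omega$, let $C_a=\{x\in C:a\in x\}$. If $z\in C-C_a$ and $x\in C_a$, then $a\in x-z$, so by (i) the color of $xz$ is $f_z(a)$. This does not depend on $x$, and so $C_a$ is a module. As $P$ is prime, $|C_a|\leq 1$ or $C_a=C$.

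Thus an element that lies in two words of $C$ lies in all of them, and all pairs in $C$ have the same intersection. By (ii), either all these pairs have color $1$ or none of them does. This is a contradiction.
\end{proof}

{\bf Claim 2.} {\it Every set $X\subset V$ with $|X|\geq d^{16d}$ spans all $s+1$ colors.}

\begin{proof}
By~\eqref{param} and Lemma~\ref{sample}, $X$ is mixed. Given $c\in[s]$, choose a spread family $Y\subset X$ whose core $S$ has the parity required by (ii). Lemma~\ref{labels} gives $x,y\in Y$ with $x\cap y=S$ that satisfy (i), so $xy$ has color $c$. Applied with $c=0$, the same lemma gives a pair in $X$ that satisfies (i) for no $c\in[s]$, and this pair has color $0$.
\end{proof}

\subsection{Part II : The bounds.}
Given a large $N$, let $d$ be least with $d^{2d^2}\geq N$, and restrict the coloring to $N$ words of $V$. Then $\log N=(2+o(1))d^2\log d$ and $\log\log N=(2+o(1))\log d$, so
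\[ 16d\log d=(8+o(1))\sqrt{\log N\log\log N}. \]
Together with Claims 1 and 2, this proves Theorem~\ref{main}. \qed

\medskip

For Theorem~\ref{three}, let $s=3$ and let $P$ be the rainbow triangle. Given a large $t$, let $d$ be greatest with $d^{16d}\leq t$. Then $\log t=(16+o(1))d\log d$ and $\log\log t=(1+o(1))\log d$. By Claims 1 and 2 and Lemma~\ref{empty},
\[ \log R(K_t^+;3)>2d^2\log d=\Bigl(\frac1{128}+o(1)\Bigr)\frac{(\log t)^2}{\log\log t}. \]
This proves Theorem~\ref{three}. \qed

\subsection{Part III : Patterns with an unused color.}
We now prove Corollary~\ref{char}. If $P$ has a prime subpattern, then $k-1\geq 2$. Theorem~\ref{main}, applied to that subpattern with $s=k-1$, shows that the conjecture fails for $P$.

The converse is the substitution argument of Alon, Pach and Solymosi~\cite{APS}. Suppose $P$ has no prime subpattern. We show by induction on $|V(P)|$ that there is an integer $b$ such that, for all $t\geq 2$, every $k$-coloring on $t^b$ vertices with no homogeneous $t$-set contains $P$. This is equivalent to the conjecture for $P$. If $P$ has at most two vertices, then $b=1$ works. Otherwise $P$ has a module $M$ with $2\leq|M|<|V(P)|$. Fix $v\in M$. Let $P_1$ be the subpattern on $(V(P)-M)\cup\{v\}$, let $h=|V(P_1)|$, and let $P_2$ be the subpattern on $M$. By induction some $b'$ works for both $P_1$ and $P_2$. Put $m=t^{b'}$ and $N=m^{h+1}$.

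In a coloring of $K_N$ with no homogeneous $t$-set, every $m$-set contains $P_1$, so there are at least $\binom Nh/\binom mh\geq(N/m)^h$ embeddings of $P_1$. Hence some embedding of $P_1-v$ extends to $P_1$ in at least $N/m^h=m$ ways. The possible images of $v$ contain a copy of $P_2$, and this completes a copy of $P$. So $b=(h+1)b'$ works. \qed

\section{Proof of Theorem~\ref{two}}\label{prooftwo}

The lower bound is the number of vertices of $K_t^+$. For the upper bound, let $n=256t^2$ and let the triples of $U_0=[n]$ be $2$-colored. We sample $8t$ vertices in turn. For $i=1,\dots,8t$, choose $v_i$ uniformly at random from $U_{i-1}$. Apply Lemma~\ref{local} to $v_i$ and $U_{i-1}-\{v_i\}$ to get $c_i$, $m_i$, $A_i$, $E_i$ and $F_i$, and put
\[ U_i=U_{i-1}-(\{v_i\}\cup A_i\cup F_i). \]
Each step removes at most $12t$ vertices, so $|U_i|\geq n-96t^2\geq n/2$ throughout. The sets $A_i$ are pairwise disjoint and contain none of the sampled vertices. For $j>i$ we have $v_j\in U_i$, so (a) and (b) of Lemma~\ref{local} hold with $v=v_i$ and $u=v_j$.

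Let $X_i$ be the number of $j>i$ with $v_j\in E_i$. Conditioned on the first $i$ steps,
\[ \mathbb E(X_i)\leq 8t\cdot\frac{2m_i}{n/2}=\frac{m_i}{8t}. \]
Call $i$ {\em good} if $X_i\leq m_i/(4t)$. By Markov's inequality, each $i$ is good with probability at least $1/2$ (if $m_i=0$, then $X_i=0$). So some outcome has at least $4t$ good indices, and $2t$ of these have the same color $c_i=c$.

Let $H$ be the $3$-graph of color $c$, and keep these $2t$ indices in their original order. A pair $v_iv_j$ with $i<j$ has $|L_H(v_iv_j)|\geq m_i$, and it can be poor only if $v_j\in E_i$. So both conditions of Lemma~\ref{expand} hold, and $H$ contains $K_t^+$. \qed

\end{document}
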